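\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,times}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\cone}{cone}
\newcommand{\step}[2]{\vskip.1in\noindent\textsc{Step #1.} \emph{#2}\vskip.05in}

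\begin{document}

\title{Connected sums in higher-dimensional contact topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every odd dimension at least $13$ there are two tight contact structures on the sphere whose connected sum is overtwisted, and two tight convex hypersurfaces whose connected sum is overtwisted. These spheres also carry infinitely many tight contact structures with vanishing contact homology. Tightness is proved using sheaves in positive characteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In dimension $3$, tightness can often be verified one piece at a time. Two basic results of this kind come from convex surface theory \cite{Gir91}. Giroux's criterion \cite{Gir01} reads off the tightness of the germ along a closed convex surface from its dividing set, and Colin's theorem \cite{Col97} says that the connected sum of two tight contact $3$-manifolds is tight. Borman, Eliashberg and Murphy \cite{BEM15} extended the dichotomy between tight and overtwisted contact structures to all dimensions, and one would like to know how much of the cut-and-paste theory extends with it.

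\subsection{Connected sums and convex hypersurfaces}

The simplest gluing problem is the following:

\begin{question}\label{q:sum}
Is the connected sum of two closed tight contact manifolds of dimension at least $5$ tight?
\end{question}

The answer is yes when both summands have nonzero contact homology. This is how Bowden, Gironella, Moreno and Zhou \cite{BGMZ22} get around the question in their construction of tight nonfillable contact structures. A counterexample therefore requires a tight contact manifold whose contact homology vanishes. Such manifolds were found in dimension $3$ by Avdek \cite{Avd23a}; see Avdek, Li and Zhou \cite{ALZ26} for many more. Their tightness is detected by Heegaard Floer homology.

In this paper we answer Question~\ref{q:sum} in the negative. We prove in Theorem~\ref{thm:main} that {\em for every $n\geq 6$ and every $r$ there are tight contact structures $\xi_1,\dots,\xi_r$ on $S^{2n+1}$ such that $\xi_i\#\xi_j$ is overtwisted if and only if $i\neq j$.} It follows that $S^{2n+1}$ has infinitely many tight contact structures with vanishing contact homology (Corollary~\ref{cor:CH}).

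Honda and Huang \cite{HH18} asked when the germ along a convex hypersurface is overtwisted, and constructed the first overtwisted examples in higher dimensions; another is due to Chiang and Niederkr\"uger-Eid \cite{CN25}. Avdek \cite{Avd23b} solved the corresponding problem for contact homology. By Giroux's criterion, the connected sum of two tight convex surfaces at points of their dividing sets is tight. We show in Theorem~\ref{thm:hypersurface} that this also fails for $n\geq 6$, so that no higher-dimensional criterion can treat the summands separately.

Our construction needs $n\geq 6$, and we do not know the answer to:

\begin{question}
Does connected sum preserve tightness in dimensions $5$, $7$, $9$ and $11$?
\end{question}

\subsection{Tightness in characteristic $p$}

The summands are tight for incompatible reasons, one for each prime. Given a map $g:S^3\to S^3$, we glue two open subsets of $J^1\R^n$ by a contactomorphism $\psi_g$ which rotates an $S^3$-factor by $g$ on one half of the overlap and is the identity on the other half. We then find a loose Legendrian sphere $K$ such that $\psi_g(K)$ is the standard unknot when $\deg g=1$. Let us informally write $K_d=\psi_g(K)$, where $d=\deg g$. In the manifold $X_p$ glued by a map of degree $p$, the sphere $K_d$ is isotopic to $K_{d+p}$. Hence in $X_p\# X_q$ the loose sphere $K_0$ is isotopic to the unknot $K_1$, and the sum is overtwisted by the criterion of Casals, Murphy and Presas \cite{CMP19}.

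The main point is that $X_p$ is tight. We show that $\psi_g$ acts on sheaves of $\mathbb{F}_p$-vector spaces when $g$ has degree $p$. Sheaves on the two charts can then be glued, and they distinguish the unknot from a loose sphere. The kernel which we construct has infinite rank and is produced by an Eilenberg swindle.

Several of the ideas have precedents. Symplectic invariants which vanish only in prescribed characteristics appear in the work of Abouzaid and Seidel \cite{AS10}, and the spheres $K_d$ are modeled on the $P$-loose Legendrians of Lazarev and Sylvan \cite{LS20}. They are built with the Legendrian sum, in the form studied in \cite{HH18}. The gluing map was suggested by the filling obstructions which come from Legendrian open books, as in Massot and Niederkr\"uger \cite{MN16}. The use of sheaves as Legendrian invariants is due to \cite{GKS12,STZ17}, and our thickening of kernels is a form of the wrapping studied by Kuo \cite{Kuo21}. The passage to spheres by flexible surgery follows \cite{BGMZ22}, although we need a different argument to preserve tightness.

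\vskip.1in\noindent
{\em Organization of the paper.} Section~\ref{sec:prelim} collects the known results that we use. The manifolds $X_p$ are defined in Section~\ref{sec:model} and the sphere $K$ is constructed in Section~\ref{sec:test}. In Section~\ref{sec:quant} we quantize the gluing map, and in Section~\ref{sec:tight} we deduce that $X_p$ is tight; these two sections do not depend on Section~\ref{sec:test}. In Section~\ref{sec:closed} we pass from $X_p$ to closed convex hypersurfaces and then to spheres. The main theorems are assembled in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Flexibility and convexity}

All contact structures are cooriented and all contact embeddings preserve coorientations. If $(M,\alpha)$ is contact and $(V,\lambda)$ is exact symplectic, then $M\times V$ has the contact form $\alpha+\lambda$. In particular $J^1N=T^*N\times\R_t$ has the form $dt+\lambda$, where $\lambda$ is tautological. We write $j^1f$ for the Legendrian with front $\{t=f\}$.

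Two elementary facts will be used without comment. If $V$ is $T^*N$ or $\C^k$, then a contact embedding $M\to M'$ induces one $M\times V\to M'\times V$, by rescaling $V$. If $M$ is closed, then changing $\lambda$ by an exact form does not change $M\times V$, by flowing along the Reeb field.

\begin{theorem}\label{thm:flex}
In dimension $2n+1\geq 5$ the following hold.
\begin{enumerate}
\item {\em \cite{Mur12}} Formally isotopic loose Legendrians are Legendrian isotopic.
\item {\em \cite[Theorem 1.1]{CMP19}} A contact manifold is overtwisted if and only if its standard Legendrian unknot is loose, and if and only if it contains $\R^3_{\mathrm{ot}}\times\C^{n-1}$.
\item {\em \cite[Proposition 2.12]{CMP19}} If the concave end of a flexible Weinstein cobordism is overtwisted, so is the convex end.
\item {\em \cite[Theorem 13.1]{CE12}} Let $W$ be a cobordism built from a closed contact manifold $M^{2n+1}$ with handles of index at most $n+1$. Every almost complex structure on $W$ extending the one along $M$ is homotopic, relative to $M$, to that of a flexible Weinstein structure with concave end $M$.
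\end{enumerate}
\end{theorem}

Recall from \cite[Section 2.1]{CMP19} that a loose chart can be taken to be the product of a stabilized arc in a $3$-ball with the zero section in any neighborhood $Op(Z)\subset T^*Z$, for any closed manifold $Z$. The next statement combines Gromov's $h$-principle for subcritical isotropic embeddings with the isotropic neighborhood theorem; see \cite[Section 12.4]{EM02} and \cite[Chapter 7]{CE12}.

\begin{theorem}\label{thm:sub}
Let $A\subset (M^{2n+1},\xi)$ be an isotropic disk or sphere with $\dim A<n$.
\begin{enumerate}
\item A homotopy of $A$ which is fixed near $\p A$ can be $C^0$-approximated on $A$ by a contact isotopy which is fixed near $\p A$.
\item Let $(M',\xi')$ have dimension $2n+1$. A fiberwise complex isomorphism $\xi|_A\to\xi'$ which near $\p A$ comes from a contact embedding is homotopic, relative to $Op(\p A)$, to the differential of a contact embedding of $Op(A)$. Two such embeddings with homotopic differentials are isotopic near $A$.
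\end{enumerate}
\end{theorem}

A hypersurface $\Sigma$ is {\em convex} if it has a transverse contact vector field. It is {\em tight} if its $\R$-invariant neighborhood $\Sigma\times\R$ is tight. This depends only on the germ along $\Sigma$ \cite[Section 2.3]{HH18}.

\begin{theorem}[\cite{HH19,EP22}]\label{thm:convex}
A closed cooriented hypersurface in a contact manifold can be made convex by a $C^0$-small isotopy.
\end{theorem}

\begin{definition}
Let $L,L'\subset J^1\R^n$ be closed Legendrians and let $M^{2n+1}$ be a connected contact manifold. We write $L\sim_M L'$ if $L$ and $L'$ become Legendrian isotopic in $M$ after being placed in a Darboux ball.
\end{definition}

All Darboux balls in $M$ are isotopic, so $L$ and $L'$ may be placed in different balls. Since an isotopy misses some small ball, $L\sim_M L'$ implies $L\sim_{M\# M'}L'$.

\subsection{Legendrian doubles and sums}

Let $B$ be a compact Legendrian with boundary. Its {\em double} $D(B)$ is the closed Legendrian with front $\{t^2=\rho^3\}$ in a standard neighborhood of $B$, where $\rho\geq 0$ is a small defining function for $B$. The double of a disk is a standard unknot, which we call a {\em saucer}. If $B$ is enlarged by a thin handle, then $D(B)$ changes only in an arbitrarily small neighborhood of the core of the handle.

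For a $1$-handle this is a connected sum along an isotropic arc. The connected sum of two connected Legendrians in $J^1\R^n$ which are separated by a hyperplane depends only on their isotopy classes and a choice of relative orientation \cite[Proposition 4.9]{DR16}.

If Legendrians $\Lambda_1,\Lambda_2$ meet at exactly one point, where $T\Lambda_1\oplus T\Lambda_2=\xi$, we say that they {\em touch}. Resolving this point gives the {\em Legendrian sum} $\Lambda_1\uplus\Lambda_2$ of \cite[Section 4.1]{HH18}, whose isotopy class is unchanged by isotopies of the touching pair. Suppose that near the point the two fronts are smooth sheets, one above the other. If $\Lambda_1$ is the lower sheet, the sum removes a disk from each sheet and joins the sheets along a cusp edge. If $\Lambda_1$ is the upper sheet, the sum joins them by a cone. In the latter case, if $\Lambda_2$ is a small saucer, then $\Lambda_1\uplus\Lambda_2$ is isotopic to $\Lambda_1$ by a local Reidemeister I move \cite[Section 4.2]{HH18}.

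\subsection{Sheaves}

Let $\DD(N)$ be the bounded derived category of sheaves of vector spaces over a field $\kk$ on a manifold $N$. {\em No finiteness is assumed on stalks.} We write $\MS(F)\subset T^*N$ for the microsupport. For an open conic set $\Omega$, the category $\DD(N;\Omega)$ is the quotient by the objects whose microsupport misses $\Omega$. We identify $J^1N$ with the part of the cosphere bundle of $N\times\R_t$ on which the coefficient of $dt$ is positive.

We freely use the standard bounds on the microsupports of cones, proper direct images and noncharacteristic tensor products \cite[Section 5.4]{KS90}, together with the following facts.
\begin{enumerate}
\item[(S1)] Objects on two open sets which are isomorphic on the overlap can be glued \cite[Section 1.7]{GKS12}.
\item[(S2)] For $F,F'\in \DD(N)$ we have $\mathrm{Hom}(F,F'[m])=0$ for $m\gg 0$, since sheaves on $N$ have finite homological dimension \cite[Exercise III.2]{KS90}.
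\item[(S3)] Let $J\subset T^*N$ be closed and conic. If $\MS(F)\subset J\times T^*\R$, then the same holds for the cutoff $F_{N\times I}$, for any interval $I$ \cite[Corollary 6.4.5]{KS90}.
\item[(S4)] Let $h$ be the time-one map of a compactly supported contact isotopy of the cosphere bundle of $N$. For each $F\in \DD(N)$ there is $F'\in\DD(N)$, isomorphic to $F$ outside a compact set, with $\MS(F')=h(\MS(F))$ away from the zero section \cite[Section 3]{GKS12}.
\end{enumerate}

\section{Twisted $1$-jet spaces}\label{sec:model}

\subsection{The gluing maps}

Let $G=S^3\subset\HH$ be the group of unit quaternions with the round metric. We regard $Q=\R^3_z\times G_y$ as an open subset of $\R^6=\HH\times\R^2$ via $(z,y)\mapsto(e^{z_1}y,z_2,z_3)$. A covector $a\in T^*Q$ has components $\zeta=(\zeta_1,\zeta_2,\zeta_3)$ and $\pi\in T^*G$. For $b\geq 1$ let
\[
O_b=T^*\R^6\setminus\{a\in T^*Q : |z|\leq b,\ |\zeta_1|\leq b|\pi|\}.
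\]
Then $O_b=O_b^+\cup O_b^-$, where $O_b^\pm$ consists of the covectors with $\pm\zeta_1>b|\pi|$ together with all covectors based outside $\{|z|\leq b\}$.

\begin{lemma}\label{lem:conn}
The sets $O_b^\pm$ are contractible and $O_b$ is $2$-connected.
\end{lemma}

\begin{proof}
Each $O_b^\pm$ is open with nonempty convex fibers over $\R^6$. Thus $O_b$ is homotopy equivalent to the suspension of $O_b^+\cap O_b^-\simeq\R^6\setminus G$, which is simply connected.
\end{proof}

Let $\mathcal G$ be the group of smooth maps $g:\R^3\to G$ supported in the open unit ball. The degree is a homomorphism $\mathcal G\to\Z$ whose fibers are the path components. For $g\in\mathcal G$ let $\phi_g$ denote both the diffeomorphism $(z,y)\mapsto(z,g(z)y)$ of $\R^6$ and its cotangent lift. The lift preserves $z$ and $|\pi|$, and changes $\zeta$ by at most $L_g|\pi|$, where $L_g=\sup|dg|$. For $b\geq 1+L_g$ define
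\[
\psi_g:O_b\to O_{b-L_g},\qquad \psi_g=\phi_g \text{ on } O_b^+,\qquad \psi_g=\mathrm{id}\text{ on }O_b^-.
\]
This is an open embedding which preserves $\lambda$. We have $\psi_g\psi_h=\psi_{gh}$ on $O_b$ for large $b$. We also write $\psi_g$ for its product with the identity of $T^*\R^{n-6}$ or $J^1\R^{n-6}$.

\subsection{Definition of the twisted $1$-jet space}

Let $n\geq 6$, $O=O_b\times T^*\R^{n-6}$ and $O'=\psi_g(O)$.

\begin{definition}
The contact manifold $X^n(g,b)$ is obtained by gluing the open sets
\[
X_+=\{t>0\}\cup(O\times\R),\qquad X_-=\{t<0\}\cup(O'\times\R)
\]
of $J^1\R^n$ along $\psi_g:O\times\R\to O'\times\R$.
\end{definition}

It is Hausdorff because $t$ separates the unglued parts of the two charts. Note that $X^{n+1}(g,b)=X^n(g,b)\times T^*\R$. Both charts are contractible, so $X^n(g,b)$ is homotopy equivalent to the suspension of $O$.

\begin{lemma}\label{lem:trivial}
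The contact structure of $X^n(g,b)$ is stably trivial, as a complex vector bundle, over any sphere of dimension greater than $4$.
\end{lemma}

\begin{proof}
In the frame of $TQ$ formed by the $\p_{z_i}$ and the left-invariant vector fields, $d\phi_g$ is unipotent and block triangular. Hence in the standard frame of $\R^6$ it is homotopic, relative to the complement of $\{|z|<1\}$, to left multiplication by $g(z)$ on $\HH$. The clutching map $d\psi_g$ therefore factors through $G$ up to homotopy, and the contact structure is pulled back from $S^4$. For $m>4$ every homomorphism $\pi_m(S^4)\to\pi_m(BU)$ is zero: the target vanishes for odd $m$, and for even $m$ the source is finite and the target is $\Z$.
\end{proof}

\section{A loose sphere which becomes the unknot}\label{sec:test}

The goal of this section is to construct the sphere $K$ from the introduction.

\subsection{Some lemmas}

Let $\Lambda=G\subset\R^4$ be the standard unknot in $S^7\subset\C^4$. We identify a neighborhood of $\Lambda$ with a neighborhood of the zero section of $J^1\Lambda$, preserving the contact form and the actions of $O(4)$ and of complex conjugation. For $v\in\Lambda$ let
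\[
h_v(u)=1-\langle u,v\rangle .
\]
Let $\Lambda^+$ (resp.\ $\Lambda^-$) be a small saucer in $J^1\Lambda$ which lies above (resp.\ below) the zero section and touches it at the point $1$.

\begin{lemma}\label{lem:slice}
For small $c>0$, the sphere $j^1(\pm ch_1)$ is isotopic to $\Lambda^\mp$ through Legendrian spheres in $S^7$ which touch $\Lambda$ at $1$.
\end{lemma}

\begin{proof}
By complex conjugation it suffices to treat $j^1(ch_1)$. Call a Legendrian sphere {\em round} if it is the image of $\Lambda$ under a CR automorphism. A Cayley transform sending $1$ to infinity identifies the round spheres through $1$ with the Legendrian lifts to $\C^3\times\R$ of affine Lagrangian planes, and identifies $\Lambda$ with $\R^3\times\{0\}$. Such a sphere touches $\Lambda$ exactly when its plane is transverse to $\R^3$ and its height over the intersection point is nonzero. The round spheres touching $\Lambda$ at $1$ thus form two path components, which are exchanged by conjugation.

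Call a sphere touching $\Lambda$ {\em low} if its small negative Reeb pushoff has linking number zero with $\Lambda$. The linking numbers of the two Reeb pushoffs differ by $\pm1$, and conjugation reverses the Reeb direction. Hence at most one of the two components consists of low spheres. It suffices to show that $j^1(ch_1)$ and $\Lambda^-$ are low and can be made round.

The flow of the contact Hamiltonian $1-\mathrm{Re}\,w_0$ on $S^7\subset\C^4_w$ consists of CR automorphisms fixing $1$. At time $c$ it takes $\Lambda$ to $j^1(ch_1+O(c^2))$, where the error has zero $1$-jet at $1$. Linear interpolation connects this round sphere to $j^1(ch_1)$ through touching spheres. The negative pushoff of $j^1(ch_1)$ is isotopic in $S^7\setminus\Lambda$ to $j^1(ch_1-c)$, and so to the image of $\Lambda$ under the flow of $-\mathrm{Re}\,w_0$. This hyperbolic flow moves $\Lambda$ off itself for all positive times and contracts it to a point. Thus $j^1(ch_1)$ is low.

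Finally, a Cayley transform sending $-1$ to infinity takes $\Lambda$ to the zero section of $J^1\R^3$ and takes the round sphere $S^7\cap(i\R\times\R^3)$ to a rotationally symmetric saucer. After a vertical translation and a dilation, it is a round model of $\Lambda^-$. It is low because its negative pushoff is split from $\Lambda$.
\end{proof}

Choose $\infty\in S^7\setminus\Lambda$ and a contactomorphism $S^7\setminus\{\infty\}\cong J^1\R^3$. This makes $J^1Q$ an open subset of both $S^7\times T^*G$ and $J^1\R^6$.

\begin{lemma}\label{lem:transfer}
If two closed Legendrian embeddings in $J^1Q$ are isotopic in $S^7\times T^*G$, then they are isotopic in $J^1\R^6$.
\end{lemma}

\begin{proof}
The manifold $S^7\times T^*G$ is an open subset of the ideal boundary of $\C^4\times T^*G$. Attach a Weinstein $4$-handle along the isotropic sphere $A=\{\infty\}\times G$. The result is a subcritical Weinstein structure on the ball, whose boundary is the standard $S^{13}$ by \cite[Chapter 14]{CE12}. We obtain a contact embedding $j:(S^7\times T^*G)\setminus A\to S^{13}$, and a generic Legendrian isotopy misses $A$.

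It remains to compare $j|_{J^1Q}$ with the inclusion $J^1Q\subset J^1\R^6\subset S^{13}$. A contact flow contracts $J^1Q$ to $\{0\}\times G$. Along this sphere the differentials of the two embeddings differ by an element of $\pi_3U(6)$. Changing the framing of the handle by an element of $\pi_3U(3)\cong\pi_3U(6)$ changes the difference by that element, so we can make it zero. By Theorem~\ref{thm:sub}(2) the two embeddings are then isotopic on compact sets.
\end{proof}

\begin{lemma}\label{lem:handles}
Let $K\subset O\times\R$ be a closed connected Legendrian which is loose in $J^1\R^n$, and suppose that $\psi_g(K)$ is isotopic to $D(B)$. Let $B^+$ be a Legendrian obtained from $B$ by attaching disjoint handles of index at most $n-2$. Suppose that the attaching spheres, carried to $\psi_g(K)$ by the isotopy, are null-homotopic in $O'\times\R$. Then there is a loose Legendrian $K^+\subset O\times\R$ such that $\psi_g(K^+)$ is isotopic to $D(B^+)$.
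\end{lemma}

\begin{proof}
After an ambient isotopy we have $\psi_g(K)=D(B)$. The union $A$ of the cores of the handles is homotopic, relative to its boundary, into $O'\times\R$. A generic such homotopy misses $D(B)$ away from $\p A$, since $(n-1)+n<2n+1$. By Theorem~\ref{thm:sub}(1), applied in the complement of $D(B)$, we may assume that $A\subset O'\times\R$.

Next, $K$ has a loose chart disjoint from $A'=\psi_g^{-1}(A)$. Indeed, start with a loose chart which is a closed ball meeting $K$ in a disk. A contact isotopy preserving $K$ moves $\p A'$ off this disk. The argument above then moves the rest of $A'$ off the ball in the complement of $K$. Apply the inverse isotopy to the chart.

Now make the handles so thin that $D(B^+)$ differs from $D(B)$ only in a small neighborhood of $A$, and let $K^+=\psi_g^{-1}(D(B^+))$.
\end{proof}

\subsection{Construction of the sphere}

Fix $g_1\in\mathcal G$ of degree one.

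\begin{theorem}\label{thm:test}
For all $n\geq 6$ and $b\geq 1+L_{g_1}$ there is a Legendrian sphere $K\subset O_b\times J^1\R^{n-6}$ which is loose in $J^1\R^n$ and such that $\psi_{g_1}(K)$ is a standard unknot in $J^1\R^n$.
\end{theorem}

\begin{proof}
Write $\psi=\psi_{g_1}$. We assume that $n=6$ until the last step.

\step{1}{A Legendrian sum.}

Realize $\Lambda\subset J^1\R^3$ as a rotationally symmetric saucer over the ball of radius $20b$ centered at $(-10b,0,0)$. Over $\{|z|\leq b\}$ we have $\zeta_1>0$ on its upper sheet and $\zeta_1<0$ on its lower sheet. Let
\[
\TT=\Lambda\times G\subset J^1Q .
\]
This is the double of a domain $B\cong D^3\times G$ in $\R^6$. Since $\pi=0$ on $\TT$, we have $\TT\subset O_b\times\R$. The map $\psi$ preserves $\TT$ and acts by $(u,y)\mapsto(u,\hat g(u)y)$, where $\hat g$ equals $g_1$ on the upper sheet and $1$ on the lower sheet. After composing the identification $\Lambda=G$ with a reflection if necessary, $\hat g$ has degree one. Thus $\psi|_\TT$ is isotopic to $\psi_0(u,y)=(u,uy)$.

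Consider the Morse function
\[
f(u,y)=h_1(y)-\tfrac12h_1(u)
\]
on $\TT$. Its critical values are $-1,0,1,2$, so $j^1(cf)$ touches $\TT$ at $(1,1)$. For small $c>0$ let
\[
K^0=\TT\uplus j^1(cf)\subset O_b\times\R .
\]
By the uniqueness of standard neighborhoods, $\psi(K^0)$ is isotopic to $\TT\uplus j^1(cf\circ\psi_0^{-1})$.

We will describe Legendrians in $S^7\times T^*G$ by their {\em slices}: a family of Legendrians in $S^7$ parametrized by $y\in G$ has a unique Legendrian lift. If a sphere touches $\Lambda$, then its small nonzero Reeb pushoffs are disjoint from $\Lambda$. It follows that if each member of a family of spheres touching $\Lambda$ is pushed by a small amount $\pm\kappa(y)$, where $\kappa\geq0$ has a single nondegenerate zero, then the lift touches $\TT$.

\step{2}{$K^0$ is loose.}

For $y$ near $1$, the slice of $j^1(cf)$ is $j^1(-\frac c2h_1)$ pushed up by $ch_1(y)$. Apply the isotopy of Lemma~\ref{lem:slice} before pushing up, cutting off its time parameter so that nothing changes outside a small neighborhood of $y=1$. We may assume that it misses $\infty$. This gives an isotopy of touching pairs. At the end, over a smaller neighborhood of $y=1$, the slices are $\Lambda$ and the saucer $\Lambda^+$ pushed up by $ch_1(y)$.

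Now $\TT$ is the lower sheet, so the sum creates a cusp edge. Along a radial segment in $\Lambda$, the zero section and the two sheets of the saucer form a zigzag. The front has no double points there, so after an isotopy it meets a box in the product of a zigzag with a disk. Since $\Lambda^+$ may be taken arbitrarily small, this gives a loose chart.

\step{3}{$\psi(K^0)$ is a double.}

Put $\hat y=(y-\frac12)/|y-\frac12|$ and $\kappa(y)=|y-\frac12|-\frac12$. Then
\[
f\circ\psi_0^{-1}(u,y)=\tfrac12-\langle u,y-\tfrac12\rangle=|y-\tfrac12|\,h_{\hat y}(u)-\kappa(y).
\]
The function $\kappa\geq0$ has a single nondegenerate zero, at $y=1$. Interpolate linearly to $h_{\hat y}(u)-\delta\kappa(y)$, with $\delta>0$ small. Throughout, the maximum on each slice is positive and the minimum is a negative multiple of $\kappa(y)$. Hence the pair remains touching.

The slices are now $\hat y\cdot j^1(ch_1)$ pushed down by $c\delta\kappa(y)$, where $\hat y$ acts through $G\subset O(4)$. By Lemma~\ref{lem:slice} we may replace $j^1(ch_1)$ by $\Lambda^-$. By Lemma~\ref{lem:transfer}, $\psi(K^0)$ is therefore isotopic in $J^1\R^6$ to $\TT\uplus\TT'$, where $\TT'\subset J^1\TT$ is a family of saucers over $G$ lying below the zero section and touching it at one point. Moreover $\TT'$ is isotopic to $\TT$ in $J^1\R^6$.

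The Legendrian $\TT'$ is the double of a Legendrian copy of $D^3\times G$. Shrink this copy to the union of a small disk under the touching point, a thin neighborhood of an isotropic $3$-sphere, and a band joining them. This writes $\TT'=U\#\TT''$, where $U$ is a small saucer touching $\TT$ from below and $\TT''$ is a thin copy of $\TT'$. This time $\TT$ is the upper sheet, so
\[
\TT\uplus\TT'=(\TT\uplus U)\#\TT''\cong\TT\#\TT''.
\]
The complement of $\TT$ in $J^1\R^6$ is $5$-connected. By Theorem~\ref{thm:sub}(1) we can move the $3$-sphere, and with it $\TT''$, to the other side of a hyperplane. Both summands are isotopic to $D(B)$. Hence $\psi(K^0)$ is isotopic to $D(B\natural B)$, where $B\natural B$ consists of two distant copies of $B$ joined by a Legendrian band.

\step{4}{Passing to a sphere.}

Each copy of $B$ becomes a disk in $\R^6$ after a $4$-handle is attached along $\{u_*\}\times G$, for a point $u_*$ on the cusp edge of $\Lambda$. All of the isotopies above respect the decomposition of $K^0$ into two punctured copies of $\Lambda\times G$, and the isotopy from $\TT''$ to $\TT$ was obtained by reversing them. Therefore both attaching spheres, carried to $\psi(K^0)$, are homotopic near $\TT$ to $\{u_*\}\times G$. This sphere lies in the contractible set $O_b^-\times\R\subset O'\times\R$. Lemma~\ref{lem:handles} now produces the required sphere for $n=6$, which we call $K^6$.

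\step{5}{Higher dimensions.}

Let $k=n-6>0$ and let $W\subset J^1\R^k$ be a saucer whose Reeb chord is very long. Adding the $t$-coordinates gives a contact embedding $C\times Op(W)\to J^1\R^n$, where $C\subset J^1\R^6$ is a given compact domain and $Op(W)\subset T^*W$. Take $C$ to contain $K^6$, a loose chart for it, and an isotopy from $\psi(K^6)$ to a saucer. Then $K^6\times W$ is loose, and its image under $\psi$ is isotopic to $D(D^6\times W)$.

Half of an elongated saucer in $J^1\R^{k+1}$ is a Legendrian disk with collar $D^1\times W$. Thus $D^6\times W$ becomes a Legendrian disk after a $(k+1)$-handle is attached along $\{pt\}\times W$. This sphere is null-homotopic in $\{pt\}\times J^1\R^k$, and Lemma~\ref{lem:handles} applies again.
\end{proof}

\section{Quantization of the gluing map}\label{sec:quant}

Fix a prime $p$ and let $\kk=\mathbb F_p$. Choose $g_p\in\mathcal G$ of degree $p$ with $g_p^{-1}(-1)=\{0\}$, for instance by suspending a self-map of $S^2$. In this section $\phi=\phi_{g_p}$ and $\psi=\psi_{g_p}$.

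\subsection{Controlled kernels}

A {\em kernel} is an object $A\in\DD(\R^6\times\R^6)$. Kernels are composed by convolution, with unit $\one=\kk_\Delta$, and they act on $\DD(\R^6\times N)$ for any manifold $N$. We also write $\phi$ for the constant sheaf on $\{x=\phi(x')\}$. Let
\begin{gather*}
R(A)=\{(a,a') : (a,-a')\in\MS(A)\},\\
E_b=\{(a,a')\in T^*Q\times T^*Q : |z|,|z'|\leq b,\ |\pi|=|\pi'|,\ |\zeta-\zeta'|\leq b|\pi|\}.
\end{gather*}

\begin{definition}
A kernel $A$ is {\em controlled} if, for some $b$, the set $R(A)$ is contained in the union of $E_b$ and the diagonal. It belongs to $\NN_\pm$ if $R(A)\subset E_b\cap\{\pm\zeta_1\geq-b|\pi|\}$ for some $b$. We set $\NN=\NN_+\cap\NN_-$.
\end{definition}

A controlled kernel has proper support over each factor, and on $R(A)$ we have $a=0$ if and only if $a'=0$. The standard estimate \cite[Section 1.6]{GKS12} therefore gives
\begin{equation}\label{eq:comp}
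\MS(A\circ F)\subset\{(a,\nu) : (a,a')\in R(A)\text{ and }(a',\nu)\in\MS(F)\text{ for some }a'\}
\end{equation}
for $F\in\DD(\R^6\times N)$. It follows that controlled kernels are closed under cones and composition, and that $\NN_\pm$ and $\NN$ are two-sided ideals closed under cones.

We write $A\equiv A'$ modulo one of these ideals if $A$ and $A'$ are joined by a chain of morphisms, in either direction, whose cones lie in the ideal. Inverses of kernels are always required to be controlled.

Our goal is a kernel which is invertible modulo $\NN$, is congruent to $\one$ modulo $\NN_+$, and is congruent to $\phi$ modulo $\NN_-$.

\subsection{Comparison of $\phi$ with the identity}

Call a controlled kernel $C$ {\em acyclic} if it has compact support in $\{z=z'\}\subset Q\times Q$ and $R\Gamma(Q;C|_{Q\times\{x'\}})=0$ for all $x'$.

\begin{prop}\label{prop:roof}
There are an invertible controlled kernel $A$ and morphisms $\one\leftarrow A\to\phi$ whose cones are acyclic.
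\end{prop}

\begin{proof}
Choose a smooth function $c:\R^3\to[0,\frac\pi2]$ equal to $\frac\pi2$ for $|z|\leq1$ and to $0$ for $|z|\geq 2$. Let $D\subset\mathrm{Im}\,\HH$ be the open unit ball and let
\[
e(x',v)=(\exp(c(z')v)\cdot x',\,x'),\qquad x'\in\R^6,\ v\in\overline D,
\]
where $c$ is taken to be $0$ outside $Q$. Define
\[
U=Re_*\kk_{\R^6\times\overline D},\qquad U'=Re_*\kk_{\R^6\times D}[3].
\]
Both $R(U)$ and $R(U')$ lie in the union of the graphs of the cotangent lifts of the diffeomorphisms $x'\mapsto\exp(c(z')v)x'$. Hence $U$ and $U'$ are controlled. Note that $U$ is the constant sheaf on the union of the diagonal and $\{z=z',\ d(y,y')\leq c(z)\}$, so there is a restriction map $U\to\one$.

We claim that $U'$ is inverse to $U$. Where $z=z'$ and $c(z)>0$, the stalk of $U\circ U'$ is $R\Gamma_c(\overline{B_y}\cap B_{y'})[3]$, where $B_y\subset G$ is the open ball of radius $c(z)$ about $y$. This is $\kk$ if $y=y'$. Otherwise the intersection is empty, or is a compact contractible lens with one closed contractible face removed, and the stalk is zero. Where $c(z)=0$ both kernels have the stalks of $\one$. So $U\circ U'$ is a sheaf on the diagonal with one-dimensional stalks. A nonzero covector $a$ in the microsupport of this sheaf on $\R^6$ would give $(a,0)\in R(U\circ U')$, which is impossible. Thus the sheaf is constant. The same argument applies to $U'\circ U$.

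Let $A=U\circ U\circ\phi$. It has a canonical section $1$, which generates $R\Gamma(\R^6;A|_{\R^6\times\{x'\}})=\kk$ for each $x'$. Restriction gives a morphism $A\to\phi$ which preserves $1$, so its cone is acyclic.

By adjunction, a morphism $A\to\one$ is the same as a morphism $A|_\Delta\to\kk_{\R^6}$. Let $\mathcal H\in\DD(G)$ be the direct image of the constant sheaf under the projection
\[
\{(w,h)\in G\times G : d(1,w)\leq\tfrac\pi2,\ d(w,h)\leq\tfrac\pi2\}\to G_h .
\]
Two closed hemispheres meet in a contractible set unless they are opposite, in which case they meet in $S^2$. This gives a triangle
\begin{equation}\label{eq:hemi}
\kk_G\to\mathcal H\to\kk_{\{-1\}}[-2]\xrightarrow{\ \theta\ }\kk_G[1],\qquad \theta\in H^3_{\{-1\}}(G;\kk).
\end{equation}
Over $\{|z|<1\}$ the object $A|_\Delta$ is the pullback of $\mathcal H$ by $g_p$, and away from $\{z=0\}$ it is the constant sheaf. Hence there is a triangle
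\[
\kk_{\R^6}\xrightarrow{\ 1\ } A|_\Delta\to\kk_{\{0\}\times G}[-2]\to\kk_{\R^6}[1],
\]
whose last map is $g_p^*\theta\in H^3_{\{0\}\times G}(\R^6;\kk)$. The local degree of $g_p$ at $0$ is $p$, which is zero in $\kk$. Therefore $g_p^*\theta=0$ and the first map has a retraction. The resulting morphism $A\to\one$ preserves $1$ and is an isomorphism outside $\{|z|\leq2\}$, so its cone is acyclic.
\end{proof}

\begin{remark}
The vanishing of $g_p^*\theta$ is the only place where the characteristic of $\kk$ is used.
\end{remark}

\subsection{Cutting acyclic kernels}

\begin{prop}\label{prop:cut}
If $C$ is acyclic, then there are triangles $C_-\to C_+\to C\to$ and $C'_+\to C'_-\to C\to$ with $C_\pm,C'_\pm\in\NN_\pm$.
\end{prop}

\begin{proof}
Call an object of $\DD(Q\times Q\times\R_s)$ a {\em controlled family} if, for some $b$, every point $(a,-a',\sigma\,ds)$ of its microsupport satisfies $(a,a')\in E_b$ and $|\sigma|\leq b|\pi|$. We will deform $C$ to zero in such a family.

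\step{1}{Thickening kills $C$.}

Let $U_0$ be the constant sheaf on $\{z=z',\ d(y,y')\leq\frac\pi2\}\subset Q\times Q$, and let $\iota$ be the antipodal map of $G$. Acyclicity means that $\kk_{\{z=z'\}}\circ C=0$. By \eqref{eq:hemi} we get $U_0\circ U_0\circ C\cong\iota C[-2]$. Since $\iota C$ is also acyclic,
\[
U_0^{2m}\circ C\cong\iota^mC[-2m].
\]
By (S2) we can fix $m$ so large that every morphism $U_0^{2m}\circ C\to C$ is zero. The cone of such a morphism is $H=C\oplus (U_0^{2m}\circ C)[1]$.

\step{2}{The swindle.}

Let $r:\R\to[0,\frac\pi2]$ be smooth, with compactly supported derivative. Let $\mathcal W_r$ be the direct image of $C\boxtimes\kk_{\R\times\overline D^{2m}}$ under
\[
(x,x',s,v_1,\dots,v_{2m})\mapsto(\exp(r(s)v_1)\cdots\exp(r(s)v_{2m})\cdot x,\ x',\ s).
\]
Left translations preserve $z$, $\zeta$ and $|\pi|$, and these ones vary with bounded speed in $s$. Hence $\mathcal W_r$ is a controlled family. Restriction to $v_1=\dots=v_{2m}=0$ gives a morphism $\mathcal W_r\to C\boxtimes\kk_\R$. Its cone $H_r$ is a controlled family. It vanishes where $r=0$, and it is the constant family $H$ over any open interval on which $r=\frac\pi2$.

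Let $V$ be a vector space of countably infinite dimension. Since $C$ is a summand of $H$, we have $C\oplus(H\otimes V)\cong H\otimes V$. Choose $r_1$ equal to $0$ for $|s|\leq1$ and to $\frac\pi2$ for $|s|\geq2$. Choose $r_2$ equal to $\frac\pi2$ for $|s|\leq3$ and to $0$ for $|s|\geq4$. The objects
\[
(C\boxtimes\kk_\R)\oplus(H_{r_1}\otimes V)\ \text{ on }\{|s|<3\},\qquad H_{r_2}\otimes V\ \text{ on }\{|s|>2\}
\]
are isomorphic on the overlap. Tensoring with $V$ does not enlarge microsupports. By (S1) we obtain a compactly supported controlled family $\mathcal C$ with $\mathcal C|_{s=0}\cong C$.

\step{3}{Integration along $z_1$.}

Let $\mu(x,x',s)=(x+s\p_{z_1},x')$, and put
\[
C_+=R\mu_*\mathcal C_{\{s\geq0\}},\qquad C_-=R\mu_*\mathcal C_{\{s>0\}}.
\]
These form a triangle with $C$. The hypersurface $\{s=0\}$ is noncharacteristic for $\mathcal C$. Hence $\sigma\geq-b|\pi|$ on $\MS(\mathcal C_{\{s\geq0\}})$ and $\sigma\leq b|\pi|$ on $\MS(\mathcal C_{\{s>0\}})$, while $(a,a')$ remains in $E_b$. The direct image imposes $\sigma=\zeta_1$ and moves base points by a bounded amount. Thus $C_\pm\in\NN_\pm$. Replacing $\p_{z_1}$ by $-\p_{z_1}$ gives the second triangle.
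\end{proof}

\begin{lemma}[Interpolation]\label{lem:interp}
Let $u:A\to B$ be a morphism of invertible controlled kernels with acyclic cone. Then there are controlled kernels $P,P'$, invertible modulo $\NN$, such that
\[
P\equiv A,\ P'\equiv B\pmod{\NN_+},\qquad P\equiv B,\ P'\equiv A\pmod{\NN_-}.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:cut} and the octahedral axiom, $u$ has two factorizations
\[
A\xrightarrow{i}P\xrightarrow{j}B,\qquad A\xrightarrow{i'}P'\xrightarrow{j'}B,
\]
in which the cones of $i,j'$ lie in $\NN_+$ and those of $j,i'$ lie in $\NN_-$. It remains to prove invertibility. After composing with $A^{-1}$ we may assume that $A=\one$.

Let $\Pi$ be the cone of $(i,-i'):\one\to P\oplus P'$. The cones of $P\to\Pi$ and $P'\to\Pi$ are those of $i'$ and $i$, respectively. Suppose that $v:P\to T$ and $v':P'\to T$ satisfy
\[
vi=v'i',\qquad \cone(v)\in\NN_-,\qquad\cone(v')\in\NN_+ .
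\]
Then $v$ and $v'$ factor through a single morphism $\Pi\to T$. By the octahedral axiom its cone lies in both $\NN_-$ and $\NN_+$, so $T\equiv\Pi$ modulo $\NN$.

This applies to $T=B$ with $(v,v')=(j,j')$. It also applies to $T=P\circ P'$ and $T=P'\circ P$, with $v$ induced by $i'$ and $v'$ induced by $i$. Hence $P\circ P'\equiv B\equiv P'\circ P$ modulo $\NN$, and $B$ is invertible.
\end{proof}

\subsection{The quantization}

\begin{theorem}\label{thm:quant}
There are a constant $b_p$ and controlled kernels $\Phi,\Psi$ with the following property. Let $N$ be any manifold, $\Omega=O_{b_p}\times T^*N$ and $\Omega'=\psi(\Omega)$. Then $\Phi$ and $\Psi$ induce inverse equivalences between $\DD(\R^6\times N;\Omega)$ and $\DD(\R^6\times N;\Omega')$, and
\[
\MS(\Phi\circ F)\cap\Omega'=\psi(\MS(F)\cap\Omega),\qquad \MS(\Psi\circ F)\cap\Omega=\psi^{-1}(\MS(F)\cap\Omega').
\]
\end{theorem}

\begin{proof}
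Apply Lemma~\ref{lem:interp} to the morphisms of Proposition~\ref{prop:roof}. Let $P_1$ be the kernel $P'$ for $A\to\one$ and let $P_2$ be the kernel $P$ for $A\to\phi$. Then $\Phi=P_1\circ A^{-1}\circ P_2$ satisfies
\[
\Phi\equiv\one\pmod{\NN_+},\qquad\Phi\equiv\phi\pmod{\NN_-}.
\]
It has an inverse $\Psi$ modulo $\NN$, which satisfies the same congruences with $\phi^{-1}$ in place of $\phi$.

Choose $b\geq1$ which works for $\Phi$, $\Psi$ and the finitely many cones occurring in these congruences and in $\Psi\circ\Phi\equiv\one\equiv\Phi\circ\Psi$. Let $(a,a')\in R(\Phi)$. Outside $E_b$ we have $a=a'$. Inside $E_b$ we have $a=a'$ if $\zeta_1<-b|\pi|$, and $a=\phi(a')$ if $\zeta_1>b|\pi|$. Set $b_p=2b+L_{g_p}+1$. It follows that if $a'\in O_{b_p}$ or $a\in\psi(O_{b_p})$, then both hold and $a=\psi(a')$. The analogous statement holds for $\Psi$.

By \eqref{eq:comp} the two displayed equalities hold as inclusions from left to right. In particular both functors descend to the quotient categories. The cones in $\NN$ chosen above send every object to one whose microsupport misses $O_b\times T^*N$, a set containing $\Omega$ and $\Omega'$. So the functors are inverse to each other, and the inclusions are equalities.
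\end{proof}

\section{Tightness of the twisted $1$-jet spaces}\label{sec:tight}

From now on we write $X_p^n=X^n(g_p,b_p)$, with the corresponding sets $O,O'\subset T^*\R^n$ and gluing map $\psi$.

\subsection{Sheaves on the two charts}

Let $I=(-1,1)$ and let $X^\circ\subset X_p^n$ be the union of the open sets
\[
X_+^\circ=\{t>1\}\cup(O\times(-1,\infty)),\qquad X_-^\circ=\{t<-1\}\cup(O'\times(-\infty,1)).
\]
Let $\Omega_\pm\subset T^*(\R^n\times\R)$ be the preimage of $X^\circ_\pm\subset T^*\R^n\times\R$ under the map which forgets the coefficient of $dt$. Since $O$ and $O'$ are conic, $\Omega_\pm$ contains the cone over $X^\circ_\pm$. We indicate restrictions of sheaves by the range of $t$.

\begin{definition}
A closed Legendrian $L\subset X^\circ$ is {\em quantizable} if there are objects $F_+$ on $\R^n\times(-1,\infty)$ and $F_-$ on $\R^n\times(-\infty,1)$ such that:
\begin{enumerate}
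\item away from the zero section, $\MS(F_\pm)\cap\Omega_\pm$ is the cone over $L\cap X^\circ_\pm$;
\item $\Phi\circ F_+|_I\cong F_-|_I$ in $\DD(\R^n\times I;O'\times T^*I)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:invariance}
Quantizability is invariant under Legendrian isotopy in $X^\circ$.
\end{lemma}

\begin{proof}
Extend the isotopy to a compactly supported contact isotopy. Subdividing time and cutting off the Hamiltonian, we write its time-one map as a product of time-one maps of isotopies which are each compactly supported in one chart. By Theorem~\ref{thm:quant}, condition (2) is symmetric in the two charts. It therefore suffices to treat a map $h$ supported in $X^\circ_+$.

By (S4) there is an object $F_+'$ satisfying (1) for $h(L)$. Choose $t_2\in I$ such that $h$ is the identity and $F'_+\cong F_+$ over $\{t<t_2\}$. Call an object {\em null} if its microsupport misses $O'\times T^*\R$. By (2), over $(-1,t_2)$ there are morphisms
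\[
F_-\leftarrow F_0\to\Phi\circ F'_+
\]
with null cones $C_1$ and $C_2$, respectively. Choose $-1<t_0<t_1<t_2$.

Let $F_1$ be the fiber of $\Phi\circ F'_+|_I\to(C_2)_{\{t\leq t_1\}}$. It is isomorphic to $F_0$ over $(-1,t_1)$. Let $F_2$ be the cone of
\[
(C_1)_{\{t<t_0\}}[-1]\to(F_0)_{\{t<t_0\}}\cong(F_1)_{\{t<t_0\}}\to F_1 .
\]
Then $F_2\cong F_-$ over $(-1,t_0)$. By (S3), the morphisms $F_2\leftarrow F_1\to\Phi\circ F'_+|_I$ have null cones over all of $I$.

Use (S1) to glue $F_-|_{(-\infty,t_0)}$ and $F_2$ to an object $F'_-$. Condition (2) holds for $(F'_+,F'_-)$ by construction. Condition (1) holds for $F'_-$ over $\{t<t_0\}$ because nothing has changed there, and over $I$ by Theorem~\ref{thm:quant}.
\end{proof}

\subsection{Proof of tightness}

\begin{theorem}\label{thm:tight}
The contact manifold $X^n_p$ is tight for every $n\geq6$.
\end{theorem}

\begin{proof}
Let $L\subset\{t>1\}$ be a saucer with sheets $t=f_1$ and $t=f_2$, where $f_1\leq f_2$. It is quantizable, with $F_+=\kk_{\{f_1\leq t<f_2\}}$ and $F_-=0$. Let $L'\subset\{t>1\}$ be a stabilization of $L$ along a domain of Euler characteristic zero. It is loose and formally isotopic to $L$ \cite[Sections 7.4 and 7.7]{CE12}. After a Reidemeister move, its front meets some box in the product of a zigzag with a disk.

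If $X^n_p$ is overtwisted, then $L$ is isotopic to $L'$ by Theorem~\ref{thm:flex}(1) and (2). The scaling $(a,t)\mapsto(e^sa,e^st)$ is a contact flow on $X_p^n$, and for large $s$ it moves the isotopy into $X^\circ$. By Lemma~\ref{lem:invariance}, there is then an object on $\{t>1\}$ whose microsupport, away from the zero section, is exactly the cone over the rescaled $L'$.

This is impossible, by the argument of \cite{STZ17}. A vertical line through the zigzag gives four stalks and three maps $V_3\to V_2\to V_1\to V_0$. The composition across two sheets which meet at a cusp is an isomorphism, so $V_3\to V_1$ and $V_2\to V_0$ are isomorphisms. Then so is $V_2\to V_1$, and the middle sheet is not in the microsupport.
\end{proof}

\section{Closed models}\label{sec:closed}

In this section we fix $p$ and $n\geq 6$ and write $X=X^n_p$. If $K\subset O\times\R$ is a closed Legendrian, then translation in $t$ carries it from one chart to the other, so $K\sim_X\psi(K)$. Our goal is to realize finitely many such relations on closed manifolds without losing tightness.

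\subsection{Closed convex hypersurfaces}

\begin{prop}\label{prop:closed}
Let $\mathcal L$ be a finite set of Legendrian spheres in $O\times\R$. There is a closed connected convex hypersurface $\Sigma$, with an invariant neighborhood $\Sigma\times\R\subset X$, such that:
\begin{enumerate}
\item $K\sim_{\Sigma\times\R}\psi(K)$ for all $K\in\mathcal L$;
\item the inclusion $\Sigma\to X$ factors up to homotopy through a wedge $T$ of $(n+1)$-spheres.
\end{enumerate}
\end{prop}

\begin{proof}
We construct a compact domain in $X$ and a contact vector field pointing out of it.

\step{1}{A domain in the cosphere bundle.}

Adding a multiple of $dz_2$ to all covectors preserves $O$ and commutes with $\psi$. We may thus assume that the Lagrangian projections of the spheres miss the zero section. They then project to the $(2n-1)$-dimensional contact manifold $(\Gamma,\beta)$ of unit covectors in $O$.

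After a small Legendrian perturbation, this projection is an embedding apart from curves of transverse double points and finitely many cross-caps, which occur at the critical points of $t$. Its image is a polyhedron, homotopy equivalent to a complex with cells only in dimensions $0,1,2$ and $n$. Let $V\subset\Gamma$ be a regular neighborhood of the image. By Lemma~\ref{lem:conn}, the inclusion $V\to O$ factors up to homotopy through a wedge of $n$-spheres. By Theorem~\ref{thm:convex}, we may assume that a contact vector field $w_V$ points out of $V$ along $\p V$. Write $\mathcal L_{w_V}\beta=\mu\beta$.

\step{2}{Invariant coordinates.}

Let $\Gamma_1\subset\Gamma$ be a relatively compact neighborhood of $V$. Choose positive functions $r_\pm$ on $T^*\R^n\setminus 0$, homogeneous of degree one, with $r_+=|a|$ and with $r_-\circ\psi=|a|$ over $\Gamma_1$. Choose a smooth function $m_1>0$ with $m_1(\tau)=|\tau|$ for $|\tau|\geq1$, and let $m(\tau)=\delta m_1(\tau/\delta)$ for small $\delta>0$. On $\{\pm t>0\}$ put
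\[
\tau=t/r_\pm,\qquad s=\log(r_\pm m(\tau)).
\]
Both functions extend across $\{t=0\}$ over $\Gamma_1$, and $s=\log|t|$ where $|\tau|\geq\delta$. We use $s$ as a coordinate along the scaling flow.

Where $\pm\tau\geq\delta$, the contact structure is given by $\pm ds+\lambda$ on $\{t=\pm1\}\times\R_s$. Over $\Gamma_1$ it is given by $\beta+\tau\,ds+d\ell(\tau)$, where $\ell'=1-\tau m'/m$ and $\ell(0)=0$. Since $\ell=O(\delta)$, we can remove the last term near $V$ using the Reeb flow of $\beta$. This gives coordinates near $V\times[-\delta,\delta]_\tau\times\R_s$ in which the contact form is $\beta+\tau\,ds$.

Let $x\in\R^n$ denote the base point, and for large $R$ put
\[
B_\pm=\{t=\pm1,\ |x|\leq R,\ r_\pm\leq1/\delta\},\qquad N_0=B_+\cup(V\times[-\delta,\delta])\cup B_-\subset\{s=0\}.
\]
Let $C\subset X$ be the union of two large balls, in $\{t>0\}$ and $\{t<0\}$, with the traces of the spheres of $\mathcal L$ under a translation from the first ball to the second. It is compact and connected, and it meets $\{t=0\}$ over the interior of $V$. So $C\subset N_0\times\R$ for small $\delta$ and large $R$. After scaling $C$ we have $C\subset N_0\times[2,s_0]$ for some $s_0$.

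\step{3}{The contact vector field.}

Let $v_0$ be the contact vector field whose Hamiltonian is $s$ times that of $\p_s$. Over $B_\pm$ it is the sum of $s\p_s$ and the Liouville field. Over $V\times[-\delta,\delta]$ it is $s\p_s-\tau\p_\tau$. Thus $ds(v_0)=s$, and $v_0$ points out of $N_0\times\R$ along the faces $r_\pm=1/\delta$. It is tangent to the remaining faces, namely $|x|=R$ and $\p V\times[-\delta,\delta]$.

The remaining faces are disjoint from each other, and each has an outward contact vector field. For the first we take the cotangent lift of $x\p_x$, and for the second $w_V+\mu\tau\p_\tau$. Extend these to a contact vector field $w$ by cutting off Hamiltonians. For small $\epsilon>0$, the field $v=v_0+\epsilon w$ points outward along every face of $\p N_0\times[-1,s_0]$. It also satisfies $s\,ds(v)>0$ at points of $N_0\times[-1,s_0]$ with $|s|\geq1$.

Let $N$ be obtained from $N_0\times[-1,1]$ by rounding corners transversely to $v$, and cut off $v$ far away to make it complete. Orbits cross $\p N$ only outward, so the flow embeds $\p N\times\R$ in $X$. The backward orbit of a point of $C$ stays over $N_0$ while $s$ decreases, and hence reaches $\p N$. Let $\Sigma$ be the component of $\p N$ with $C\subset\Sigma\times\R$. Then (1) holds.

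Finally, the sets $B_\pm$ and the charts $X_\pm$ are contractible. The inclusion $N\to X$ is therefore, up to homotopy, the suspension of $V\to O$. This gives (2).
\end{proof}

\subsection{From hypersurfaces to spheres}

Fix $\Sigma$ and the map $T\to X$ from Proposition~\ref{prop:closed}. By Lemma~\ref{lem:trivial}, we can fix a stable complex bundle map from the trivial bundle over $T$ to $\xi_X$ which covers it. A {\em framing} of a contact manifold or a Weinstein cobordism will mean a stable complex trivialization of its contact or tangent bundle. Let $B_R\subset\C^k$ be the ball of radius $R$.

\begin{definition}
A closed framed contact manifold $M^{2n+1}$ is {\em admissible} if there is $k\geq2$ with the following property. For every $R$ there is a contact embedding $M\times B_R\to X_p^{n+k}$ whose differential is stably homotopic to the bundle map determined by the framing of $M$ and some map $M\to T$.
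\end{definition}

\begin{lemma}\label{lem:admtight}
An admissible contact manifold is tight.
\end{lemma}

\begin{proof}
If $M$ is overtwisted, so is $M\times\C^k$, by Theorem~\ref{thm:flex}(2). An overtwisted disk lies in some $M\times B_R$, which contradicts Theorem~\ref{thm:tight}.
\end{proof}

\begin{lemma}\label{lem:circle}
Let $Y=\Sigma\times\R/l\Z$, where $l>0$. There is a framing of $Y$ for which the disjoint union of any number of copies of $Y$ is admissible.
\end{lemma}

\begin{proof}
Write the contact form on $\Sigma\times\R_s$ as $\gamma+f\,ds$, and that on $Y$ as $\alpha=\gamma+f\,du$. Let $\sigma\,d\theta$ be the tautological form on $T^*S^1$, where $S^1=\R/l\Z$. The substitution
\[
s=-q,\qquad\theta=u+q,\qquad\sigma=f+\rho
\]
identifies $\Sigma\times\R\times T^*S^1$ with $Y\times\R^2_{q,\rho}$, equipped with the form $\alpha+\rho(dq+du)$.

The forms $\alpha+\rho(dq+\nu\,du)$, $\nu\in[0,1]$, are all contact. They agree along $\{\rho=0\}$ and are invariant under translation in $q$. Since $Y$ is compact, the Gray isotopy exists for time one on $\{|\rho|<\epsilon\}$, for some $\epsilon>0$. Hence the product of $Y$ with an infinite strip embeds in $\Sigma\times\R\times T^*S^1$. The strip contains any number of disjoint strips, each symplectomorphic to $\C$.

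Multiplying by $T^*\R$ and using $S^1\times\R\subset\R^2$, we obtain disjoint contact embeddings
\[
Y\times\C^2\to\Sigma\times\R\times T^*\R^2\subset X_p^{n+2}
\]
with homotopic differentials. They are homotopic to $Y\to\Sigma\to T\to X$, and such a homotopy defines the framing.
\end{proof}

\begin{lemma}\label{lem:surgery}
Let $W$ be a framed Weinstein cobordism from $M$ to $M'$ without $0$-handles. If $M$ is admissible, so is $M'$.
\end{lemma}

\begin{proof}
We may assume that $W$ has one handle. Let $\widehat W$ be its completion at both ends, with coordinate $\sigma$ on the negative end and $M=\{\sigma=0\}$. Consider the contactization $P=\widehat W\times\C^k\times\R$, and let $A\subset W\times\{0\}\times\{0\}$ be the core of the handle.

The contactization of the symplectization $SZ$ of a contact manifold $Z$ is the product of $Z$ with a half-plane in $T^*\R$. Since $SM'\subset\widehat W$ and a half-plane is symplectomorphic to $\C$, the manifold $M'\times\C^{k+1}$ embeds in $P$. Taking $Z=X_p^{n+k}$, we also have $SZ\times\R\subset X_p^{n+k+1}$. It thus suffices to embed a neighborhood of any compact set $C\subset P$ in $SZ\times\R$, in the correct formal class.

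Let $P_R=\{\sigma<0,\ e^{-\sigma/2}|w|<R\}\subset P$, where $w\in\C^k$. This is the part $\{\sigma<0\}$ of $S(M\times B_R)\times\R$. The backward Liouville flow lifts to a contact flow on $P$. It contracts the last two factors, and it preserves $e^{-\sigma/2}|w|$ on the negative end. Hence there is $R$, depending only on $C$, such that this flow eventually moves $C$ into $P_R\cup Op(A)$, however small the neighborhood of $A$ is.

Take an embedding $M\times B_{R+1}\to Z$ as in the definition, and a contact form on $Z$ which makes it strict on $M\times B_R$. It embeds $P_R\cup Op(\p A)$ in $SZ\times\R$, preserving $\sigma$. The map $M\to T$ extends over $A$, because $T$ is $n$-connected and $\dim A\leq n+1$. Together with the framing of $W$, this gives a formal extension of the embedding over $A$. The disk $A$ is subcritical in $P$. By Theorem~\ref{thm:sub}(2) the embedding extends over $Op(A)$ in this formal class, with $A\setminus\p A$ mapped into $\{\sigma>0\}$. For a small enough neighborhood of $A$, the resulting map on $P_R\cup Op(A)$ is the required embedding.
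\end{proof}

\begin{prop}\label{prop:sphere}
Given $\mathcal L$ as in Proposition~\ref{prop:closed}, there are a closed connected contact manifold $Y'$ and a flexible Weinstein cobordism from $Y'$ to a contact sphere $(S^{2n+1},\xi)$ such that:
\begin{enumerate}
\item $K\sim_{Y'}\psi(K)$ for all $K\in\mathcal L$;
\item every connected sum of copies of $\xi$ is tight.
\end{enumerate}
\end{prop}

\begin{proof}
For large $l$, the relations of Proposition~\ref{prop:closed}(1) hold in $Y=\Sigma\times\R/l\Z$. Frame $Y$ as in Lemma~\ref{lem:circle}. The framed bordism group in dimension $2n+1$ is finite, so a connected sum $Y'$ of copies of $Y$ bounds a stably framed manifold. It satisfies (1).

Make the bounding manifold $n$-connected by framed surgery \cite{KM63} and remove a ball. The result is a cobordism $W$ from $Y'$ to $S^{2n+1}$ for which the pair $(W,S^{2n+1})$ is $n$-connected. By \cite{Wal71}, $W$ is built from $S^{2n+1}$ without handles of index at most $n$. Equivalently, it is built from $Y'$ with handles of index at most $n+1$, and we can cancel the $0$-handles.

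The stable framing gives a stable complex structure on $W$ which extends the one along $Y'$. In this range of indices it comes from an almost complex structure extending the one along $Y'$. By Theorem~\ref{thm:flex}(4), $W$ is a framed flexible Weinstein cobordism to some $(S^{2n+1},\xi)$.

A connected sum of copies of $\xi$ is the convex end of a framed Weinstein cobordism from a disjoint union of copies of $Y$. It is tight by Lemmas~\ref{lem:circle}, \ref{lem:surgery} and \ref{lem:admtight}.
\end{proof}

\section{Applications to connected sums}\label{sec:app}

\subsection{Tight spheres}

\begin{theorem}\label{thm:main}
Let $n\geq6$ and let $\mathcal P$ be a finite set of primes. There are contact structures $\xi_p$, $p\in\mathcal P$, on $S^{2n+1}$ such that $\xi_{p_1}\#\cdots\#\xi_{p_m}$ is tight if and only if $p_1=\dots=p_m$. In particular, there are two tight contact structures on $S^{2n+1}$ whose connected sum is overtwisted.
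\end{theorem}

\begin{proof}
For each pair $p\neq q$ in $\mathcal P$ choose positive integers $i,j$ with $ip-jq=1$. Then $g_{pq}=g_q^{-j}g_p^{\,i}$ has degree one, and we choose a path from $g_{pq}$ to $g_1$ in $\mathcal G$. Let $\mathcal S\subset\mathcal G$ be the finite set of all the elements
\[
g_p^{\,e}\quad(0\leq e\leq i),\qquad g_q^{\,e}g_{pq}\quad(0\leq e\leq j)
\]
which arise in this way. Choose $b$ so large that $\psi_g$ is defined on $O_b$ along all the paths, and that
\[
\psi_h(O_b)\subset O_{b_p},\qquad\psi_{g_p}\psi_h=\psi_{g_ph}\text{ on }O_b
\]
for all $h\in\mathcal S$ and $p\in\mathcal P$.

Let $K$ be the loose sphere given by Theorem~\ref{thm:test} for this $b$, and write $K_h=\psi_h(K)$. Each $K_{g_{pq}}$ is isotopic to $K_{g_1}$, and so is a standard unknot. For each $p$, apply Proposition~\ref{prop:sphere} to $\mathcal L=\{K_h : h\in\mathcal S\}$ to obtain $Y'_p$ and $\xi_p$. All connected sums of copies of a single $\xi_p$ are tight.

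Now let $p\neq q$. Since $g_q^{\,j}g_{pq}=g_p^{\,i}$, repeated use of Proposition~\ref{prop:sphere}(1) gives
\begin{equation}\label{eq:chain}
K\sim_{Y'_p}K_{g_p^i}\qquad\text{and}\qquad K_{g_p^i}\sim_{Y'_q}K_{g_{pq}} .
\end{equation}
Thus the standard unknot is loose in $Y'_p\#Y'_q$, which is therefore overtwisted. The handles of the two flexible cobordisms can be attached away from the connected sum region. This gives a flexible Weinstein cobordism from $Y'_p\#Y'_q$ to $\xi_p\#\xi_q$. By Theorem~\ref{thm:flex}(3), $\xi_p\#\xi_q$ is overtwisted, and so is every sum which contains it.
\end{proof}

\begin{cor}\label{cor:CH}
For $n\geq6$, the sphere $S^{2n+1}$ has infinitely many pairwise noncontactomorphic tight contact structures with vanishing contact homology.
\end{cor}

\begin{proof}
Contact homology is a unital $\mathbb Q$-algebra, and the $1$-handle cobordism induces a unital map
\[
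CH(\xi_p\#\xi_q)\to CH(\xi_p)\otimes CH(\xi_q);
\]
see \cite{Par19}. For $p\neq q$ the source vanishes by \cite{BvK10,CMP19}. Hence $CH(\xi_p)\neq0$ for at most one $p\in\mathcal P$. Moreover $\xi_p\not\cong\xi_q$, because $\xi_p\#\xi_p$ is tight and $\xi_p\#\xi_q$ is not. The set $\mathcal P$ can be arbitrarily large.
\end{proof}

\subsection{Tight convex hypersurfaces}

Given closed convex hypersurfaces $\Sigma$ and $\Sigma'$, join $\Sigma\times(-\infty,0]$ to $\Sigma'\times(-\infty,0]$ by a thin contact $1$-handle attached at points of the dividing sets. The new convex boundary is their {\em connected sum} $\Sigma\#\Sigma'$. Its positive and negative regions are the boundary connected sums of the original ones.

\begin{theorem}\label{thm:hypersurface}
For $n\geq6$ there are closed connected tight convex hypersurfaces $\Sigma,\Sigma'$ of dimension $2n$ such that $\Sigma\#\Sigma'$ is overtwisted.
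\end{theorem}

\begin{proof}
Take $\mathcal P=\{2,3\}$ in the proof of Theorem~\ref{thm:main}. Let $\Sigma\subset X^n_2$ and $\Sigma'\subset X^n_3$ be the hypersurfaces given by Proposition~\ref{prop:closed} for the set $\mathcal L$. They are tight by Theorem~\ref{thm:tight}.

The two relations in \eqref{eq:chain} already hold in $\Sigma\times\R$ and $\Sigma'\times\R$, respectively. By general position, the isotopies miss the lines over the feet of the handle. Away from small neighborhoods of the feet, $\Sigma\#\Sigma'$ and its transverse contact vector field agree with the original ones. Hence both relations hold in $(\Sigma\#\Sigma')\times\R$. The standard unknot is loose there, and Theorem~\ref{thm:flex}(2) applies.
\end{proof}

\end{document}
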